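\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{mainthm}{Main Theorem}

\renewcommand{\phi}{\varphi}
\renewcommand{\subset}{\subseteq}
\renewcommand{\L}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Res}{Res}

\title[A well-defined dlt zeta function]{A well-defined dlt zeta function and the strong monodromy conjecture}
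\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nicaise, Potemans and Veys showed that Xu's dlt motivic zeta function depends on the chosen dlt modification and violates the monodromy conjecture, and they left open whether it can be repaired. We repair it by replacing the stringy motive of each stratum by that of its source, in the sense of Koll\'ar. We then prove that the topological version of the new invariant satisfies the strong monodromy conjecture, including the bound on the orders of the poles, for every regular function on a smooth complex variety of any dimension.
\end{abstract}
\maketitle

\section{Introduction}
Consider a non-constant regular function $f$ on a smooth complex variety $X$. The {\em strong monodromy conjecture} predicts that the poles of its topological and motivic zeta functions \cite{DL1,DL2} are roots of the Bernstein--Sato polynomial $b_f(s)$. In its sharpest form, it also bounds the order of a pole by the multiplicity of the root. Each divisor on a log resolution gives a candidate pole $-\nu/N$, but many of these numbers are not roots. A proof must therefore produce roots and also explain cancellations.

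Xu \cite{Xu} proposed to attack the problem with the minimal model program. He wrote down a zeta function on a dlt modification of $(X,Z(f)_{red})$, whose coefficients are the stringy motives of the strata. Nicaise, Potemans and Veys \cite{NPV} found that this function depends on the modification, and they report poles that do not even give monodromy eigenvalues. In Section 5 of \cite{NPV} they raise the question whether some variant of the construction is well-defined.

Biesbrouck, Budur, Nicaise and Veys \cite{BBNV} obtained an invariant by giving up the motives and keeping only the birational types of the strata. They conjectured that it satisfies the monodromy conjecture. More recently, Budur, Shi and Zuo \cite{BSZ} proved that every boundary divisor of the {\em log canonical} modification gives a root of $b_f(s)$, which settles the conjecture for the remarkable poles of \cite{BDSZ}. Their theorem does not address multiplicities, or the divisors of a dlt modification that are contracted on the log canonical one. In arbitrary dimension, the strong conjecture is also known for poles of order at least $\dim(X)-1$ \cite{NX,Es} and for hyperplane arrangements \cite{DY}.

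In this article we modify Xu's coefficients. The result is a series $Z^{src}_f(s)$ with values in the same ring as Xu's function, together with a topological version $Z^{src}_{f,top}(s)\in\Q(s)$ (Definition \ref{def:zeta}).

\begin{mainthm}
Let $f$ be a non-constant regular function on a smooth quasi-projective complex variety.
\begin{enumerate}
\item[i.] The functions $Z^{src}_f(s)$ and $Z^{src}_{f,top}(s)$ are independent of the dlt modification.
\item[ii.] The product $b_f(s)Z^{src}_{f,top}(s)$ is a polynomial.
\end{enumerate}
\end{mainthm}

Most of the work goes into the second statement. We prove it separately for the contribution of each log canonical center (Theorem \ref{thm:main}). The case of centers of codimension one is the theorem of Budur, Shi and Zuo quoted above.

The main step uses the strictness of direct images of mixed Hodge modules to turn Bernstein's equation for $f$ into a two-variable functional equation for any logarithmic pluricanonical form (Proposition \ref{prop:fe}). From there, as in \cite{BSZ}, we pass to poles by means of an archimedean integral. Its leading term is computed with the residual measures of \cite{CLT,BJ}.

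We do not prove the monodromy conjecture for the Denef--Loeser zeta functions in general. Section \ref{sec:comments} explains what remains to be done.

\section{Preliminaries and notation}
\subsection{Modifications and strata}\label{ss:mod}
We work over $\C$ and use the terminology of \cite{Ko} for singularities of pairs. Let $X$ be smooth and quasi-projective of dimension $n$, and let $f$ be a non-constant regular function on $X$. We put $D=Z(f)_{red}$ and $U=X\setminus D$. The polynomial $b_f(s)$ is the monic polynomial of least degree such that $b_f(s)f^s\in\cD_X[s]f^{s+1}$ locally on $X$.

A {\em dlt modification} is a projective birational morphism $g\colon Y\to X$ such that $Y$ is $\Q$-factorial, $(Y,\Delta)$ is dlt and $K_Y+\Delta$ is $g$-nef. Here $\Delta$ is the birational transform of $D$ plus the reduced exceptional divisor. Asking instead for an lc pair with relatively ample log canonical divisor, without $\Q$-factoriality, defines the {\em log canonical modification} $\pi\colon(S,B)\to(X,D)$. It exists and is unique by \cite{OX}. By the negativity lemma, $g$ and $\pi$ are isomorphisms over $U$ and the two pairs are crepant birational. Since $K_S+B$ is $\pi$-ample, we get a morphism
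\[
p\colon Y\to S,\qquad K_Y+\Delta=p^*(K_S+B).
\]

Let $E_i$ be the components of $\Delta$, and write
\[
g^*Z(f)=\sum_i N_iE_i,\qquad K_{Y/X}=\sum_i(\nu_i-1)E_i .
\]
All the $N_i$ are positive. A {\em stratum} is an irreducible component of an intersection of some of the $E_i$, where we allow $Y$ itself. For a stratum $E$ we put $I(E)=\{i\mid E\subset E_i\}$. The cardinality of this set is the codimension of $E$.

A {\em center} is the image of a stratum under $p$. Thus the centers are $S$ and the log canonical centers of $(S,B)$, and they do not depend on $Y$. For a center $Z$, we denote by $\mathring Z$ the complement in $Z$ of all strictly smaller centers.

\subsection{Sources}
A {\em source} of a center $Z$ is a stratum $W$ that is minimal among the strata with $p(W)=Z$. We equip it with the different $\Diff_W(\Delta)$. The following statement collects what we need from Theorems 4.40 and 4.45 of \cite{Ko}.

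\begin{thm}[Koll\'ar]\label{thm:kollar}
Let $Z$ be a center.
\begin{enumerate}
\item[i.] Every stratum $E$ with $Z\subset p(E)$ contains a source of $Z$.
\item[ii.] Any two sources of $Z$ on $Y$ are $\P^1$-linked. In particular, there is a crepant birational map between them over $Z$, which is compatible with Poincar\'e residues of $r$-canonical forms for sufficiently divisible even $r$.
\item[iii.] The crepant birational class over $Z$ of a source $(W,\Diff_W(\Delta))$ does not depend on $Y$.
\end{enumerate}
\end{thm}

All sources of $Z$ therefore have the same codimension, which we denote by $k(Z)$. A stratum $E$ with $Z\subset p(E)$ has codimension at most $k(Z)$, with equality if and only if it is a source of $Z$.

\subsection{Stringy invariants}
Take a log resolution of a klt pair. Let $F_j$ be the exceptional divisors and the transforms of the boundary components, and let $a_j>0$ be their log discrepancies. Denote by $\mathring F_J$ the set of points that lie on $F_j$ precisely for $j\in J$. The stringy motive and the stringy Euler number of the pair are
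\[
\cE_{st}=\sum_J[\mathring F_J]\prod_{j\in J}\frac{\L-1}{\L^{a_j}-1},\qquad
e_{st}=\sum_J\chi(\mathring F_J)\prod_{j\in J}\frac1{a_j}.
\]
The first lies in the completed Grothendieck ring of varieties with roots of $\L$ adjoined. Both are independent of the resolution \cite{Ba}. Hence they agree for two pairs that have a common proper log resolution with the same log discrepancies.

\subsection{$V$-filtrations and Hodge modules}\label{ss:hodge}
Assume here that $X$ is affine. We use algebraic left $\cD$-modules, and on affine varieties we identify them with their global sections. Let $\tau$ be the coordinate on $\Gm$ and put $\theta=\tau\partial_\tau$. Let $j\colon X\times\Gm\to X\times\P^1$ be the inclusion, and write $q$ for the projection of either variety to $X$.

Let $Q$ be a $\cD$-module on $X\times\Gm$ that is a subquotient of an iterated extension of modules underlying mixed Hodge modules. Then $j_*Q$ has decreasing, rationally indexed Kashiwara--Malgrange filtrations $V_0$ and $V_\infty$ along $\tau=0$ and $\tau=\infty$. We index them in such a way that
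\[
\theta-\beta\ \text{ is nilpotent on }\gr^\beta_{V_0},\qquad
-\theta-\beta\ \text{ is nilpotent on }\gr^\beta_{V_\infty}.
\]
All morphisms of $\cD$-modules are strict for these filtrations \cite[\S3.1]{Sa1}. We put
\[
L(Q)=\{\eta\in Q\mid \eta\in V_0^0\text{ and }\eta\in V^0_\infty\}.
\]
This is a $\cD_X[\theta]$-submodule of $Q$. If $\theta$ acts locally finitely on $Q$, then the generalized eigenspaces of $\theta$ split both filtrations, so that
\begin{equation}\label{eq:mono}
L(Q)=\{\eta\in Q\mid\theta^K\eta=0\text{ for }K\gg0\}.
\end{equation}

Suppose that $Q$ underlies a mixed Hodge module, with Hodge filtration $F$. Besides the general formalism of \cite{Sa2}, we use the following two facts.
\begin{enumerate}
\item[(H1)] Near $\tau=0$, the sheaf $F_\ell(j_*Q)$ contains $V_0^{-1}\cap j_*(F_\ell Q)$. The same holds at $\tau=\infty$. See \cite[\S3.2]{Sa1} and \cite[Proposition 2.8]{Sa2}.
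\item[(H2)] Filter the relative de Rham complex of $j_*Q$, placed in degrees $-1$ and $0$, by the subcomplexes
\[
F_{\ell-1}(j_*Q)\longrightarrow F_\ell(j_*Q)\otimes\Omega^1_{\P^1}.
\]
Then $R^iq_*$ commutes with $\gr^F$. This is strictness of the direct image \cite[Theorem 2.14]{Sa2}.
\end{enumerate}

\section{The source zeta function}
\subsection{Definition and invariance}
Let $W$ be a source of a center $Z$. Every smaller stratum in $W$ maps to a center strictly contained in $Z$. Thus the restriction of $(W,\Diff_W(\Delta))$ to $W\cap p^{-1}(\mathring Z)$ is klt. We denote its stringy motive by $\cE(Z)$ and its stringy Euler number by $e(Z)$.

\begin{defn}\label{def:zeta}
The {\em source zeta function} of $f$ is
\[
Z^{src}_f(s)=\L^{-n}\sum_E\cE(p(E))\,(\L-1)^{k(p(E))-|I(E)|}\prod_{i\in I(E)}\frac{\L-1}{\L^{N_is+\nu_i}-1},
\]
where $E$ runs over the strata of $(Y,\Delta)$. Its topological version is
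\[
Z^{src}_{f,top}(s)=\sum_Ze(Z)R_Z(s),\qquad
R_Z(s)=\sum_W\prod_{i\in I(W)}\frac1{N_is+\nu_i},
\]
where $Z$ runs over the centers and $W$ over the sources of $Z$.
\end{defn}

The second formula arises from the first by the usual specialization $\L\to1$. We have made two changes to Xu's definition. A stratum that is not a source is treated as a torus bundle over a source. From a source we remove the entire preimage of the smaller centers, rather than just the smaller strata. If $(S,B)$ is itself a dlt modification, neither change has any effect, and we recover Xu's formula on $S$.

\begin{prop}\label{prop:inv}
The elements $\cE(Z)$, $e(Z)$, $R_Z(s)$, $Z^{src}_f(s)$ and $Z^{src}_{f,top}(s)$ are independent of the dlt modification.
\end{prop}
\begin{proof}
The variety $W\cap p^{-1}(\mathring Z)$ is proper over $\mathring Z$. Theorem \ref{thm:kollar} thus shows that $\cE(Z)$, $e(Z)$ and $k(Z)$ depend only on $Z$.

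The log canonical places of $(S,B)$ are those of $(Y,\Delta)$. Since the latter pair is dlt, their positive integer multiples are exactly the monomial valuations $v$ with positive integer weights $(m_i)_{i\in I(E)}$ at the generic points of the strata $E$. Such a valuation has center $p(E)$ on $S$. It satisfies $v(f)=\sum m_iN_i$, and its log discrepancy over $X$ is $A_X(v)=\sum m_i\nu_i$. For $Z\neq S$, expanding geometric series gives
\begin{equation}\label{eq:places}
\sum_{p(E)=Z}\ \prod_{i\in I(E)}\frac1{\L^{N_is+\nu_i}-1}=\sum_v\L^{-v(f)s-A_X(v)},
\end{equation}
where $v$ runs over the positive integer multiples of the log canonical places with center $Z$ (compare the intrinsic description in \cite{BBNV}). The right hand side does not involve $Y$. For $Z=S$ the left hand side is $1$. This proves the assertion for $Z^{src}_f(s)$.

Finally, take $s>0$ and replace $\L$ in \eqref{eq:places} by a real number $u>1$. After multiplication by $(u-1)^{k(Z)}$, the limit for $u\to1$ is $R_Z(s)$.
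\end{proof}

\subsection{Poles}
The second part of the Main Theorem follows from the next statement, which we prove in Section \ref{sec:proof}.

\begin{thm}\label{thm:main}
For every center $Z$, the product $b_f(s)R_Z(s)$ is a polynomial.
\end{thm}

Replacing $X$ by an open subset that meets $\pi(Z)$ does not change $R_Z(s)$. The theorem therefore also holds with the local Bernstein--Sato polynomial at any point of $\pi(Z)$.

\begin{cor}
If $p$ is an isomorphism at the generic point of a stratum $E$, then $\prod_{i\in I(E)}(N_is+\nu_i)$ divides $b_f(s)$.
\end{cor}
\begin{proof}
The fibers of $p$ are connected, so $E$ is the only stratum with image $p(E)$.
\end{proof}

For a divisor $E$, this gives the root in Theorem 1.3 of \cite{BSZ}.

\begin{cor}\label{cor:toroidal}
Suppose that $S\setminus B\subset S$ is a toroidal embedding without self-intersection. Then the Denef--Loeser topological zeta function $Z_{f,top}(s)$ equals $Z^{src}_{f,top}(s)$. In particular, $b_f(s)Z_{f,top}(s)$ is a polynomial.
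\end{cor}
\begin{proof}
A projective toroidal resolution $Y\to S$ is log crepant. It is thus both a log resolution and a dlt modification of $(X,D)$. Each open stratum of $Y$ is a fiber bundle over some $\mathring Z$, with fiber a disjoint union of tori. Its Euler characteristic vanishes unless these tori are points. They are points exactly when its closure $W$ is a source, and then the open stratum is $W\cap p^{-1}(\mathring Z)$, with Euler characteristic $e(Z)$.
\end{proof}

\subsection{Examples}
First take $f=x^4+x^2y^2+y^6+z^3$, with the notation of Section 3 of \cite{NPV}. The additional divisor $E_3$ in Example 1 of that article is not a source, so its stringy motive no longer enters. The flopping curves in Example 2 are contracted by $p$ to a point of the smaller center $p(E_1\cap E_2)$, so they are removed from $E_1$ and $E_2$. The model $X_1$ has a single zero-dimensional stratum. For its image $Z$ we find
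\[
R_Z(s)=\frac1{(s+1)(12s+10)(6s+5)},
\]
so that $(s+1)(s+\frac56)^2$ divides $b_f(s)$.

Divisors contracted by $p$ may or may not contribute poles. In the next two cases, $a$ and $b$ are distinct positive integers, $S=X$, the blow-up of the origin is a dlt modification, and $Z$ is the origin. For $f=x^ay^b$ on $\A^2$ we have
\[
R_Z(s)=\frac1{(a+b)s+2}\Bigl(\frac1{as+1}+\frac1{bs+1}\Bigr)=\frac1{(as+1)(bs+1)}.
\]
For $f=x^a(x^2+yz)^b$ on $\A^3$ we have
\[
R_Z(s)=\frac2{(as+1)(bs+1)((a+2b)s+3)}.
\]
Here Theorem \ref{thm:main} yields the root $-3/(a+2b)$, which comes from no divisor on $S$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We may assume that $Z\neq S$, and that $X$ is affine and has \'etale coordinates $x_1,\ldots,x_n$. Put $\omega=dx_1\wedge\cdots\wedge dx_n$. Fix a positive rational number $\alpha$, and let $m\geq0$ be the multiplicity of $-\alpha$ as a root of $b_f(s)$. We must show that $R_Z(s)$ has a pole of order at most $m$ at $-\alpha$.

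\subsection{A lemma on Hodge modules}
We keep the notation of Section \ref{ss:hodge}.

\begin{lem}\label{lem:hodge}
Let $Q$ underlie a mixed Hodge module on $X\times\Gm$, with $F_{\ell_0-1}Q=0$. Let $\xi\in F_{\ell_0}Q$, and assume that $\xi=(\theta-1)\eta$ for some $\eta\in L(Q)$. Then $\theta^K\xi=0$ for $K\gg0$.
\end{lem}
\begin{proof}
Suppose first that $\theta$ is injective on $Q$. We claim that $\eta=0$. The functor $R^{-1}q_*$ vanishes on the relative de Rham complex of $j_*Q$, because it computes the kernel of $\theta$. By (H2), the map
\[
d\colon\Gamma\bigl(\gr^F_\ell(j_*Q)\bigr)\to\Gamma\bigl(\gr^F_{\ell+1}(j_*Q)\otimes\Omega^1_{\P^1}\bigr)
\]
is then injective for every $\ell$.

Assume that $\eta\in F_\ell Q$ with $\ell\geq\ell_0$. Then $\theta\eta=\eta+\xi$ also lies in $F_\ell Q$, and both $\eta$ and $\theta\eta$ lie in $L(Q)$. By (H1), $\eta$ is a global section of $F_\ell(j_*Q)$, and $d\eta=\theta\eta\cdot d\tau/\tau$ is a global section of $F_\ell(j_*Q)\otimes\Omega^1_{\P^1}$. The injectivity of $d$ gives $\eta\in F_{\ell-1}Q$. By descending induction, $\eta\in F_{\ell_0-1}Q=0$, and thus $\xi=0$.

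In general, the $\cD$-submodule generated by $\ker\theta$ is the image of the adjunction morphism $q^*(\mathcal H^{-1}q_*Q)[1]\to Q$. It therefore underlies a mixed Hodge submodule, and $\theta$ acts locally finitely on it. Divide by this submodule and repeat. Since $Q$ has finite length, we obtain a mixed Hodge submodule $Q'$ such that $\theta$ is locally finite on $Q'$ and injective on $Q/Q'$. By the first case, $\xi$ lies in $Q'\cap L(Q)=L(Q')$. Now apply \eqref{eq:mono}.
\end{proof}

\subsection{A functional equation for pluricanonical forms}\label{ss:fe}
Let $r$ be a sufficiently divisible even integer; in particular, $r\alpha\in\Z$ and $r(K_S+B)$ is Cartier. Let $\sigma$ be any non-zero section of $\cO_S(r(K_S+B))$. On $U$ we can write
\[
\sigma=h\,f^{-r\alpha}\omega^{\otimes r},\qquad h\in\cO(U).
\]
Consider the smooth affine scheme
\[
T=\{(x,z,w)\in U\times\Gm^2\mid z^r=h(x),\ w^r=f(x)\}.
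\]
It is \'etale over $X$ and may be disconnected. On $T$ we write $f^{-\alpha}$ for $w^{-r\alpha}$, and we set $\Omega=zf^{-\alpha}\omega$. Then $\Omega^{\otimes r}=\sigma$.

The morphism $\gamma=(x,z)\colon T\to X\times\Gm$ is finite over $U\times\Gm$. Extend it to a projective morphism $\overline\gamma\colon\overline T\to X\times\P^1$, where $\overline T$ is smooth and $\overline T\setminus T$ is a divisor with strict normal crossings. We record two properties.
\begin{enumerate}
\item[(T1)] The form $\Omega$ has at most logarithmic poles on $\overline T$. Indeed, $\sigma$ is a logarithmic pluricanonical form on every log resolution of the lc pair $(S,B)$, and such forms remain logarithmic after pullback.
\item[(T2)] If $z$ does not vanish along a component of $\overline T\setminus T$, then $f$ vanishes along it. Indeed, $z$ is integral over $\cO(U)$, and $\gamma$ is proper over $U\times\Gm$.
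\end{enumerate}

\begin{prop}\label{prop:fe}
There exist $K\geq0$, a polynomial $c(s)$ with $c(0)\neq0$, and finitely many operators $P_a\in\cD_X[s,t]$, $a\in\Z$, such that
\[
c(s)\,s^mt^K\cdot f^{s-\alpha}z^{t+1}=\sum_aP_a\cdot f^{s-\alpha+1}z^{t+1+a}\qquad\text{on }T.
\]
\end{prop}

The point is that the exponent of $s$ is still $m$. For $t=-1$, an equation of this kind is just Bernstein's equation.

\begin{proof}
{\em Step 1: the modules.} Put
\[
\cM=\cO(T)[s,t]\,f^sz^t,\qquad \xi=f^{s-\alpha}z^{t+1}\in\cM .
\]
The ring $\cD_X[s]$ acts on $\cM$ in the natural way. We let $\tau$ act by the substitution $t\mapsto t+1$, and $\theta$ by multiplication by $-t$. This makes $\cM$ a $\cD_{X\times\Gm}[s]$-module.

By Malgrange's description of graph embeddings, $M=\cM/s\cM$ is the direct image $\gamma_+\cO_T$, and $\cM$ is the direct image of $M$ under the graph embedding of $f$. Since $\gamma$ is affine and quasi-finite, $M$ underlies the mixed Hodge module $\gamma_*\Q^H_T[n]$. The lowest step of its Hodge filtration is the direct image of the sheaf of logarithmic $n$-forms on $\overline T$. The element $\xi$ corresponds to $\Omega$. By (T1), it lies in the lowest step of the Hodge filtration of $\cM$.

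Let $V_f$ be the Kashiwara--Malgrange filtration of $\cM$ along $f$, indexed so that $s+\beta$ is nilpotent on $\gr^\beta_{V_f}$. Write $M_l=\cM/s^l\cM$; this is an iterated extension of copies of $M$. We have
\begin{equation}\label{eq:orders}
\xi\in V_f^0\cM,\qquad f\xi\in V_f^1\cM,\qquad (\xi\bmod s^l)\in L(M_l)\quad\text{for all }l\geq1.
\end{equation}
This is Lichtin's computation \cite{Li}. Each of the functions $f$, $z$ and $z^{-1}$ is, near its zero locus on $\overline T$, a unit times a monomial $\prod y_i^{c_i}$. For a logarithmic form, the Euler operator of such a function is annihilated, modulo the next step of the $V$-filtration, by a product of linear factors with roots $b/c_i$, where $b\geq0$ is an integer. In the case of $z^{\pm1}$, the factor $f^s$ changes these roots only by multiples of $s$, which is nilpotent on $M_l$. Thus the form lies in $V^0$ on $\overline T$. The assertions on $\xi$ follow because $V$-filtrations commute with projective direct images \cite[Proposition 3.3.17]{Sa1}. Finally, $f\xi$ is obtained from $\xi$ by the shift $s\mapsto s+1$, which maps $V^0_f$ to $V^1_f$.

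Put $\Phi=\gr^0_{V_f}\cM$. It underlies the mixed Hodge module of unipotent vanishing cycles of $M$ along $f$, and its Hodge filtration is induced by that of $\cM$, up to a shift. Up to sign, $s$ acts as the monodromy operator $\Phi\to\Phi(-1)$, which is a nilpotent morphism of mixed Hodge modules.

The action of $s$ on $\cM/V_f^{>0}\cM$ is locally finite, and $\Phi$ is its generalized eigenspace for the eigenvalue $0$. Projection onto this eigenspace gives a $\cD_{X\times\Gm}[s]$-linear map
\[
\rho\colon\cM\to\Phi,
\]
which factors through $M_l$ for $l\gg0$. The element $\rho(\xi)$ lies in the lowest step of the induced Hodge filtration, and $\rho(f\xi)=0$.

\smallskip
{\em Step 2: Bernstein's equation.} Choose $P\in\cD_X[s]$ such that
\[
Pf^{s-\alpha+1}=b_f(s-\alpha)f^{s-\alpha}.
\]
The element $b_f(s-\alpha)\xi-Pf\xi$ of $\cM$ vanishes under the specialization $t=-1$. It is therefore divisible by $t+1=1-\theta$, and we can write
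\begin{equation}\label{eq:bern}
b_f(s-\alpha)\xi-Pf\xi=(\theta-1)y,\qquad y\in\cM .
\end{equation}
We have $b_f(s-\alpha)=s^mu(s)$ with $u(0)\neq0$, and $u(s)$ is an automorphism of $\Phi$. With $\eta=u(s)^{-1}\rho(y)$ we obtain
\begin{equation}\label{eq:exact}
s^m\rho(\xi)=(\theta-1)\eta .
\end{equation}

\smallskip
{\em Step 3: we have $\eta\in L(\Phi)$.} By \eqref{eq:orders}, the left hand side of \eqref{eq:exact} lies in $L(\Phi)$. The operator $\theta-1$ is bijective on $\gr^\beta_{V_0}$ for $\beta\neq1$, and on $\gr^\beta_{V_\infty}$ for $\beta\neq-1$. Hence $\eta\in V_0^0$ and $\eta\in V_\infty^{-1}$. For the same reason, it is enough to show that the class of $\rho(y)$ in $\gr^{-1}_{V_\infty}\Phi$ vanishes. We do this by letting $l$ grow, in the spirit of \cite{Be}.

The left hand side of \eqref{eq:bern} maps into $L(M_l)$. So the image of $y$ in $M_l$ lies in $V_\infty^{-1}$, and its class $y_l$ in $\gr^{-1}_{V_\infty}M_l$ belongs to
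\[
C_l=\ker\bigl(\theta-1\colon\gr^{-1}_{V_\infty}M_l\to\gr^{-1}_{V_\infty}M_l\bigr).
\]
We claim that $s^{n+1}C_l=0$ for every $l$.

Under the Riemann--Hilbert correspondence, $M_l$ corresponds to $R\gamma_*\mathcal L_l[n]$. Here $\mathcal L_l$ is the rank one local system of $\C[s]/(s^l)$-modules on $T$ defined by $f^s$. The module $C_l$ is the kernel of the monodromy operator on the unipotent nearby cycles at $\tau=\infty$. It thus corresponds to ${}^p\mathcal H^{-1}$ of the restriction of $Rj_*R\gamma_*\mathcal L_l[n]$ to $X\times\{\infty\}$. By proper base change, this restriction is the direct image of $\mathcal K[n]$, where
\[
\mathcal K=(R\iota_*\mathcal L_l)|_{z=\infty},\qquad\iota\colon T\hookrightarrow\overline T.
\]

The stalks of $\mathcal K$ compute the cohomology of the local fundamental groups, which are free abelian of rank at most $n$, with coefficients in $\mathcal L_l$. By (T2), each of these groups has an element that acts by $\exp(2\pi\sqrt{-1}Ns)$ for some non-zero integer $N$. An abelian group acts trivially on its own cohomology, and $\exp(2\pi\sqrt{-1}Ns)-1$ is $s$ times a unit. So $s$ annihilates the cohomology sheaves of $\mathcal K$. These are concentrated in degrees $0,\ldots,n$, whence $s^{n+1}$ is zero on $\mathcal K$ in the derived category. This proves the claim.

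The kernel of $s^{n+1}$ on $M_l$ is the image of $s^{l-n-1}$. Since $\gr^{-1}_{V_\infty}$ is exact, $y_l$ is divisible by $s^{l-n-1}$. For large $l$, its image in $\gr^{-1}_{V_\infty}\Phi$ is therefore zero, as required.

\smallskip
{\em Step 4: conclusion.} By \eqref{eq:exact}, the image $\overline\eta$ of $\eta$ in $\Phi/s^m\Phi$ satisfies $\theta\overline\eta=\overline\eta$. Thus $\theta$ is locally finite on the submodule generated by $\overline\eta$. By Step 3 and \eqref{eq:mono}, a power of $\theta$ annihilates $\overline\eta$. Hence $\overline\eta=0$, which means that $\eta\in L(s^m\Phi)$.

Multiplication by $s^m$ identifies the $\cD$-module $s^m\Phi$ with $Q=\Phi/\ker(s^m)$, which underlies a mixed Hodge module quotient of $\Phi$. By \eqref{eq:exact}, the image of $\rho(\xi)$ in $Q$ satisfies the hypotheses of Lemma \ref{lem:hodge}. We conclude that $s^m\theta^K\rho(\xi)=0$ in $\Phi$ for some $K$. In other words,
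\[
s^mt^K\xi\in V_f^{>0}\cM .
\]

For any $\beta>0$, there is then a polynomial $c(s)$ with negative roots such that $c(s)s^mt^K\xi\in V_f^\beta\cM$. By the Artin--Rees property of good filtrations, we have
\[
V_f^\beta\cM\cap\cD_{X\times\Gm}[s]\,\xi\subset\cD_{X\times\Gm}[s]\,f\xi\qquad\text{for }\beta\gg0 .
\]
Every element of $\cD_{X\times\Gm}[s]$ has the form $\sum_aP_a\tau^a$ with $P_a\in\cD_X[s,t]$. This gives the required equation.
\end{proof}

\subsection{An archimedean integral}
Let $\phi$ be a smooth function with compact support on $X(\C)$. The form $\sigma$ defines a positive measure $|\sigma|^{2/r}$ on $U(\C)$. We put
\[
J(s,t)=\int_{U(\C)}\phi\,|f|^{2s}|h|^{2t/r}|\sigma|^{2/r}
=\frac1{r^2}\int_{T(\C)}\phi\,|f|^{2s}|z|^{2t}|\Omega|^2 .
\]
This converges when $\Re(t)\geq0$ and $\Re(s)$ is large compared to $\Re(t)$. Integration by parts in normal crossings coordinates extends it to a meromorphic function on $\C^2$, with poles along affine lines.

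\begin{lem}\label{lem:order}
The function $J(s,t)$ has a pole of order at most $m$ along the line $s=0$.
\end{lem}
\begin{proof}
Multiply the equation in Proposition \ref{prop:fe} by $\phi\,\overline f^{\,s-\alpha}\,\overline z^{\,t+1}|\omega|^2$ and integrate over $T(\C)$. The operators $P_a$ commute with antiholomorphic functions. For $\Re(s)\gg\Re(t)\gg0$ we can integrate by parts without boundary terms, and we find
\[
r^2c(s)s^mt^KJ(s,t)=\sum_a\int_{T(\C)}(P_a^*\phi)\,f z^a\,|f|^{2s}|z|^{2t}|\Omega|^2,
\]
where $P_a^*$ is the formal adjoint of $P_a$.

We continue the integrals on the right by computing on $\overline T$. A boundary component $G$ contributes polar lines of the form
\[
\ord_G(f)\,s+\ord_G(z)\,t=\text{constant}.
\]
Such a line can equal $s=0$ only if $\ord_G(z)=0$. In that case $\ord_G(f)>0$ by (T2). By (T1), the extra factor $f$ makes the integral converge along $G$ for $\Re(s)>-1/2$. So the right hand side has no pole along $s=0$. Since $c(s)t^K$ does not vanish identically on this line, the lemma follows.
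\end{proof}

\subsection{End of the proof}
We now choose $\sigma$ and $\phi$ so as to isolate the center $Z$. Since $X$ is affine, $K_S+B$ is ample. For sufficiently divisible $r$, we can thus take $\sigma$ to vanish on every center that does not contain $Z$, but not on $Z$. We take $\phi\geq0$, with $\phi>0$ at some point of $\pi(Z)$. Put $k=k(Z)$.

Choose a log resolution $Y'\to Y$ of the union of $\Delta$ and the zero divisor of $p^*\sigma$, which is an isomorphism over the open set where $(Y,\Delta)$ is snc and $p^*\sigma\neq0$. For a prime divisor $G$ over $Y$, put
\[
a_G=1+\ord_G(\sigma)/r,
\]
where $\sigma$ is viewed as a rational $r$-canonical form. Then $a_G\geq0$. Equality holds if and only if $G$ is a log canonical place of $(Y,\Delta)$ whose center is not contained in the zero divisor of $p^*\sigma$.

Such a center is a stratum $E$ with $Z\subset p(E)$, and $Y'\to Y$ is an isomorphism over its generic point. Hence the divisors on $Y'$ with $a_G=0$, and the components of their intersections, are exactly the birational transforms of these strata. By Theorem \ref{thm:kollar}, at most $k$ of these divisors pass through any point, and their $k$-fold intersections correspond to the sources of $Z$.

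If $a_{E_i}=0$, then $\ord_{E_i}(h)/r=\alpha N_i-\nu_i$. For such $i$ we put
\[
\lambda_i(s,t)=N_is+(\alpha N_i-\nu_i)t .
\]
A partition of unity on $Y'(\C)$ writes $J$ as a finite sum of integrals
\[
\int\psi(y,s,t)\prod_{i\in I}|y_i|^{2\lambda_i(s,t)-2}\prod_{j\notin I}|y_j|^{2a_j+2\mu_j(s,t)-2}\,|dy|^2 .
\]
Here $|I|\leq k$, the $a_j$ are positive and the $\mu_j$ are linear forms. The function $\psi$ is smooth with compact support in $y$ and holomorphic in $(s,t)$. Near the origin of $\C^2$, such an integral equals $H(s,t)/\prod_{i\in I}\lambda_i$ with $H$ holomorphic. Up to a positive constant that depends only on $|I|$, the value $H(0,0)$ is the integral of $\psi(y,0,0)\prod_{j\notin I}|y_j|^{2a_j-2}$ over the locus where $y_i=0$ for all $i\in I$.

Let $\Lambda$ be the product of all the forms $\lambda_i$. It follows that $\Lambda J$ is holomorphic at the origin. Its homogeneous component of degree $\deg(\Lambda)-k$ is a positive multiple of
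\[
\Lambda\cdot\sum_W\frac{c_W}{\prod_{i\in I(W)}\lambda_i},\qquad
c_W=\int_{W(\C)}\phi\,|\Res_W\sigma|^{2/r},
\]
where $W$ runs over the sources of $Z$. Each $c_W$ is finite, because no further divisor with $a_G=0$ meets the transform of $W$. It is positive by the choice of $\sigma$ and $\phi$. Since $\phi$ is pulled back from $X$, Theorem \ref{thm:kollar}(ii) shows that $c_W$ does not depend on $W$.

Let $s^d$ be the exact power of $s$ that divides $\Lambda$. By Lemma \ref{lem:order}, $s^d$ divides $s^m\Lambda J$, and hence each of its homogeneous components. Therefore the homogeneous rational function
\[
\sum_W\prod_{i\in I(W)}\frac1{\lambda_i(s,t)}
\]
has a pole of order at most $m$ along $s=0$. Since $\lambda_i(s,-1)=N_i(s-\alpha)+\nu_i$, its restriction to $t=-1$ is $R_Z(s-\alpha)$. Thus $R_Z(s)$ has a pole of order at most $m$ at $-\alpha$. \qed

\section{Further comments}\label{sec:comments}
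Our bound on poles concerns the topological version of the source zeta function. The motivic version involves the whole lattice sum \eqref{eq:places}, of which $R_Z(s)$ is only the limit for $\L\to1$. The archimedean integral detects this limit, but we do not see how to extract the other terms from it. We have therefore not proved that all poles of $Z^{src}_f(s)$, or of the birational zeta function of \cite{BBNV}, are roots of $b_f(s)$.

Outside situations such as that of Corollary \ref{cor:toroidal}, the Denef--Loeser zeta functions can have further poles, which come from divisors that appear on no dlt modification. For example, if $f=x^2+y^2+z^2$ then $(\A^3,Z(f))$ is already dlt, and $-1$ is the only pole of $Z^{src}_{f,top}(s)$, whereas $Z_{f,top}(s)$ also has a pole at $-3/2$. Logarithmic pluricanonical forms have no residue along such divisors, so these poles call for a different argument.

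\begin{thebibliography}{BBNV}
\bibitem[Ba]{Ba} V.~Batyrev. Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs. {\em J. Eur. Math. Soc.} 1 (1999), 5--33.
\bibitem[Be]{Be} A.~Beilinson. How to glue perverse sheaves. In {\em $K$-theory, arithmetic and geometry}, Lecture Notes in Math. 1289, Springer, 1987, 42--51.
\bibitem[BBNV]{BBNV} T.~Biesbrouck, N.~Budur, J.~Nicaise and W.~Veys. Birational zeta functions. arXiv:2509.03352.
\bibitem[BJ]{BJ} S.~Boucksom and M.~Jonsson. Tropical and non-Archimedean limits of degenerating families of volume forms. {\em J. \'Ec. polytech. Math.} 4 (2017), 87--139.
\bibitem[BDSZ]{BDSZ} N.~Budur, E.~de Lorenzo Poza, Q.~Shi and H.~Zuo. A remarkable subset of poles of the motivic zeta function. arXiv:2602.13508.
\bibitem[BSZ]{BSZ} N.~Budur, Q.~Shi and H.~Zuo. The monodromy conjecture for remarkable poles. arXiv:2611.30999.
\bibitem[CLT]{CLT} A.~Chambert-Loir and Y.~Tschinkel. Igusa integrals and volume asymptotics in analytic and adelic geometry. {\em Confluentes Math.} 2 (2010), 351--429.
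\bibitem[DY]{DY} D.~Davis and R.~Yang. Multivariate $V$-filtrations and the Strong Monodromy Conjecture for hyperplane arrangements. arXiv:2605.25314.
\bibitem[DL1]{DL1} J.~Denef and F.~Loeser. Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques. {\em J. Amer. Math. Soc.} 5 (1992), 705--720.
\bibitem[DL2]{DL2} J.~Denef and F.~Loeser. Motivic Igusa zeta functions. {\em J. Algebraic Geom.} 7 (1998), 505--537.
\bibitem[Es]{Es} A.~Esterov. The monodromy conjecture for high order poles, and norms of residue antiderivatives. arXiv:2610.22111.
\bibitem[Ko]{Ko} J.~Koll\'ar. {\em Singularities of the minimal model program}. Cambridge Tracts in Math. 200, Cambridge University Press, 2013.
\bibitem[Li]{Li} B.~Lichtin. Poles of $|f(z,w)|^{2s}$ and roots of the $b$-function. {\em Ark. Mat.} 27 (1989), 283--304.
\bibitem[NPV]{NPV} J.~Nicaise, N.~Potemans and W.~Veys. The dlt motivic zeta function is not well-defined. arXiv:2112.00609.
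\bibitem[NX]{NX} J.~Nicaise and C.~Xu. Poles of maximal order of motivic zeta functions. {\em Duke Math. J.} 165 (2016), 217--243.
\bibitem[OX]{OX} Y.~Odaka and C.~Xu. Log-canonical models of singular pairs and its applications. {\em Math. Res. Lett.} 19 (2012), 325--334.
\bibitem[Sa1]{Sa1} M.~Saito. Modules de Hodge polarisables. {\em Publ. Res. Inst. Math. Sci.} 24 (1988), 849--995.
\bibitem[Sa2]{Sa2} M.~Saito. Mixed Hodge modules. {\em Publ. Res. Inst. Math. Sci.} 26 (1990), 221--333.
\bibitem[Xu]{Xu} C.~Xu. Motivic zeta function via dlt modification. arXiv:1408.4708.
\end{thebibliography}
\end{document}
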